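\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\St}{S}
\DeclareMathOperator{\Po}{P}
\DeclareMathOperator{\Va}{V}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Minimal Stein covers and polydisc atlases of complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex manifold of dimension $n$ is a union of $n+1$ Stein open subsets. For every compact manifold, K\"ahler or not, this is the minimal number. We also prove that every connected complex manifold of dimension $n$ is a union of $2n+1$ polydiscs, and is the image of one polydisc under a locally biholomorphic map with at most $2n+1$ points in each fibre. These two bounds are attained by complex tori. The second replaces the bound $(2n+1)4^n+2$ of Forn\ae ss and Stout.
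\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent
Let $X$ be a second countable complex manifold of complex dimension $n\ge1$. By Grauert's theorem \cite{Gr}, an open subset of $X$ is {\it Stein} if and only if it carries a smooth strictly plurisubharmonic exhaustion function. We do not require Stein sets to be connected, so a disjoint union of Stein open sets is Stein. We refer to \cite{Fo} for the basic theory. The simplest Stein manifold is $\Delta^n$, where $\Delta\subset\CC$ is the open unit disc.

\medskip\noindent
{\bf Definition.} A {\it polydisc} in $X$ is an open subset biholomorphic to $\Delta^n$.

\medskip\noindent
Polydiscs are the standard charts of complex geometry, and Stein covers are the covers that compute the cohomology of coherent sheaves. This leads to the following

\medskip\noindent
{\bf Problem.} {\it How many polydiscs, and how many Stein open subsets, does it take to cover $X$?}

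\medskip\noindent
Write $\Po(X)$ and $\St(X)$ for these two numbers. Let $\Va(X)$ be the least $v$ for which there is a surjective locally biholomorphic map $\Delta^n\to X$ with at most $v$ points in each fibre.

The study of polydiscs in general complex manifolds goes back to Forn\ae ss and Stout \cite{FS1,FS2}, who proved that $\Va(X)\le(2n+1)4^n+2$ for every connected $X$. Our first result gives the best possible constant.

\medskip\noindent
{\bf Theorem 1.} {\it Every connected complex manifold $X$ of dimension $n$ satisfies
\[
\Po(X)\le 2n+1\qquad\text{and}\qquad \Va(X)\le 2n+1 .
\]
For complex tori both inequalities are equalities.}

\medskip
The number $2n+1$ is the one that dimension theory suggests for a space of real dimension $2n$. For Stein covers, cohomology suggests $n+1$ instead, since coherent cohomology vanishes above degree $n$. A projective manifold is indeed covered by the complements of $n+1$ generic hyperplane sections. This argument needs ample divisors, and a general compact complex manifold may have no divisors at all. The algebraic analogue even fails: a complete non-projective variety may need more than $n+1$ affine open sets, see \cite{RV}. We know of no earlier bound below $2n+1$ that holds for all compact complex manifolds. Our main result closes this gap.

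\medskip\noindent
{\bf Theorem 2.} {\it Every complex manifold $X$ of dimension $n$ is a union of $n+1$ Stein open subsets. If $X$ is compact, then}
\[
\St(X)=n+1 .
\]

\medskip
More generally, every closed analytic subset of dimension $q$ in a complex manifold lies in a union of $q+1$ Stein open subsets of that manifold, see Corollary~\ref{c:sub}.

The method comes from the work of Chekanov, van Koert and Schlenk \cite{CKS} on contact atlases, which builds on the symplectic atlases of Rudyak and Schlenk \cite{RS}. One covers the manifold by many pieces, coloured like a brick wall so that pieces of one colour are disjoint, and then merges each colour into a single chart. Only the number of colours matters. For Theorem~1 we use a wall of cubes and the merging of polydiscs from \cite{FS1,FS2}. For Theorem~2 we stagger the bricks along the level sets of one function, much as \cite{CKS} does for $S^2\times S^1$. Each brick is the complement of a thickened, almost holomorphic divisor, so each colour removes two real dimensions instead of one. These divisors are made from peak functions as in Donaldson's work \cite{Do}, with random coefficients as in \cite{SZ}.

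\medskip
Section~\ref{s:lower} contains the lower bounds. In Section~\ref{s:poly} we merge polydiscs, and in Section~\ref{s:proof1} we prove Theorem~1. Theorem~2 is proved in Sections~\ref{s:slice} and~\ref{s:bricks}, which are independent of the two preceding ones. Section~\ref{s:further} collects consequences and questions.

\section{Lower bounds}\label{s:lower}

\begin{proposition}\label{p:lowS}
If $X$ is compact, then $\St(X)\ge n+1$.
\end{proposition}

\begin{proof}
Finite intersections of Stein open subsets are Stein. By Cartan's Theorem~B and Leray's theorem, the alternating \v Cech complex of a cover by $m$ Stein sets computes coherent cohomology, which therefore vanishes in degrees $\ge m$. By Serre duality, $H^n(X,\Omega^n_X)\neq0$.
\end{proof}

\begin{proposition}\label{p:lowP}
If $X=\CC^n/\Gamma$ is a torus, then $\Po(X)\ge2n+1$ and $\Va(X)\ge2n+1$.
\end{proposition}

\begin{proof}
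Polydiscs are contractible, and $X$ has $2n$ classes of degree one with non-zero cup product. This gives the first inequality.

Let $f\colon\Delta^n\to X$ be onto and locally biholomorphic, and lift it to $F\colon\Delta^n\to\CC^n$. By compactness, $f(r\Delta^n)=X$ for some $r<1$. The $\Gamma$-translates of the bounded open set $\Omega=F(r\Delta^n)$ cover $\CC^n$. Lebesgue's covering theorem \cite{En}, applied to a large cube, gives a point $y$ lying in $2n+1$ translates $\Omega+\gamma_i$. The distinct points $y-\gamma_i\in\Omega$ yield $2n+1$ points in one fibre of $f$.
\end{proof}

\section{Polydiscs}\label{s:poly}

\noindent
A {\it coordinate cube} is a compact set which, in some holomorphic chart, is a cube with edges parallel to the real and imaginary axes. Its interior is a product of squares, and hence a polydisc. The following statement takes the place of the merging of contact balls in \cite{CKS}. It is essentially due to Forn\ae ss and Stout \cite{FS1,FS2}, and we include a proof of the form we need.

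\begin{proposition}\label{p:merge}
In a connected complex manifold $Y$, the union of a locally finite family of disjoint coordinate cubes is contained in a single polydisc.
\end{proposition}

We use the Mergelyan theorem for maps to manifolds \cite[Theorem~3.8.1]{Fo} in the following form.

\medskip\noindent
{\it Let $K$ and $K\cup M$ be polynomially convex compact subsets of $\CC^n$, where $M$ is a smooth compact totally real submanifold, possibly with boundary. Let $U\supset K$ be open, and let $g\colon U\cup M\to Y$ be holomorphic on $U$ and smooth on $M$. Then there are holomorphic maps $G_\nu$ from neighbourhoods of $K\cup M$ to $Y$ that converge to $g$ uniformly on $K$ and in $C^1$ on $M$.}

\medskip
Fix a complete metric on $Y$ and a closed cube $E\subset\CC^{n-1}$ centred at $0$. A {\it closed polydisc with base $L$} is an injective holomorphic map $f$ from a neighbourhood of $L\times E$ to $Y$, where $L\subset\Delta$ is a closed Jordan region with piecewise smooth boundary. By its image we mean $f(L\times E)$. Removing a locally finite family of disjoint such images leaves $Y$ connected.

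\begin{lemma}\label{l:two}
Let $f_0,f_1$ be closed polydiscs with disjoint bases $L_0,L_1$ and disjoint images. Then there is a closed polydisc $f$ whose base contains $L_0\cup L_1$ in its interior and which is as close as we wish to $f_i$ on $L_i\times E$.
\end{lemma}

\begin{proof}
Choose slightly larger regions $L_i'$ and a slightly larger cube $E'$ such that $f_0,f_1$ together form an injective holomorphic map $g$ near $K=(L_0'\cup L_1')\times E'$. Join $\partial L_0$ to $\partial L_1$ by a smooth arc $I\subset\Delta$ that otherwise misses $L_0\cup L_1$ and crosses each $\partial L_i'$ once, transversally. Let $M=I\times B$, where $B$ is a small closed ball about $0$ in $\RR^{n-1}$. The set $K\cup M$ is polynomially convex. Indeed, $L_0'\cup I\cup L_1'$ has connected complement, the points of $I$ outside $L_0'\cup L_1'$ are peak points for this set, and the fibres of $K\cup M$ over it are convex.

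Since $Y\setminus g(K)$ is connected, we can extend $g$ smoothly over $I\times\{0\}$ so that it embeds this arc and is injective on $K\cup(I\times\{0\})$. Since $GL_{n-1}(\CC)$ is connected, we can extend it further over $M$ so that, along $I\times\{0\}$, it sends a real basis of $TM$ to a complex basis of $TY$. Let $G_\nu$ be as in the Mergelyan theorem, and put
\[
T=\bigl((L_0\cup L_1)\times E\bigr)\cup\bigl(I\times\{0\}\bigr).
\]
We have $G_\nu\to g$ in $C^1$ on $M$ and on compact subsets of $\Int K$. Hence, for large $\nu$, the map $G=G_\nu$ is injective on $T$ and has invertible differential along $T$. It is therefore injective on an open neighbourhood $N$ of $T$.

On $L_0\cup I\cup L_1$ choose a continuous function $h_0$ with values in $(0,1]$ which equals $1$ on $L_0\cup L_1$ and decreases so fast on $I$ that $\{z_1\}\times h_0(z_1)E\subset N$ for all $z_1$. By the classical Mergelyan theorem, $\log h_0$ is a uniform limit of polynomials $p$. For a good approximation $p$, the map
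\[
f(z_1,z')=G\bigl(z_1,e^{p(z_1)}z'\bigr)
\]
is defined and injective near $(L_0\cup I\cup L_1)\times E$, and is close to $f_i$ on $L_i\times E$. As its base we take a thin Jordan neighbourhood of $L_0\cup I\cup L_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:merge}]
Enlarge the given cubes $P_i$ slightly to disjoint cubes $P_i'$ that still form a locally finite family. Each $P_i'$ is the image of a closed polydisc $g_i$ whose base is a small square, which we may place anywhere in $\Delta$.

Put $f_1=g_1$. Suppose that $f_m$ has base $L_m$ and that its image misses $P_i'$ for all $i>m$. Apply Lemma~\ref{l:two} to $f_m$ and $g_{m+1}$ in the connected manifold $Y\setminus\bigcup_{i>m+1}P_i'$, and call the result $f_{m+1}$. The union $\Omega$ of the increasing regions $\Int L_m$ is a simply connected domain in $\Delta$, so $\Omega\times\Int E$ is biholomorphic to $\Delta^n$.

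If the errors decrease fast enough, the maps $f_m$ converge locally uniformly to a map $f\colon\Omega\times\Int E\to Y$ whose image contains every $P_i$. Here we use that covering a compact subset of the interior of the image is stable under small perturbations. In particular the Jacobian of $f$ is not identically zero, so $f$ is injective by Hurwitz's theorem. If the family is finite, we simply stop after the last cube.
\end{proof}

\section{Proof of Theorem 1}\label{s:proof1}

\noindent
{\bf Idea of the proof.} In \cite{CKS}, cubes coming from different charts are made disjoint by contact isotopies. There are no such isotopies in the holomorphic category. Instead, we let each colour fill all of $X$ except for countably many real hypersurfaces. For generic choices, no point is missed by $2n+1$ colours.

\bigskip\noindent
{\bf 1. The cover by cubes}

\medskip\noindent
Fix a countable locally finite atlas with relatively compact chart domains. Let $\Xi$ be the countable set of real and imaginary parts of its coordinate functions, and let $D\subset\RR$ be the set of dyadic rationals. For $\tau\in\RR$ put
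\[
N(\tau)=\bigcup_{\xi\in\Xi}\xi^{-1}(\tau+D).
\]
This set has measure zero. For $\xi_0,\dots,\xi_{2n}\in\Xi$, the map $(\xi_0,\dots,\xi_{2n})$ sends an open subset of $X$ to a null set in $\RR^{2n+1}$. Choosing $(\tau_0,\dots,\tau_{2n})$ outside all $D^{2n+1}$-translates of these null sets, we obtain
\begin{equation}\label{e:empty}
N(\tau_0)\cap\dots\cap N(\tau_{2n})=\emptyset .
\end{equation}
Choose distinct points $p_1,\dots,p_{2n}$ outside all the $N(\tau_j)$. Set $S_0=\{p_1,\dots,p_{2n}\}$, and $S_j=\{p_j\}$ for $j\ge1$.

\begin{lemma}\label{l:cubes}
There are locally finite families $\mathcal C_0,\dots,\mathcal C_{2n}$ of coordinate cubes which together cover $X$, such that the cubes of $\mathcal C_j$ are disjoint and miss $S_j$.
\end{lemma}

\begin{proof}
Fix $j$. In each chart take the closed dyadic cubes of all sizes, translated by $(\tau_j,\dots,\tau_j)$, that lie in the range of the chart. Enumerate all of them as $Q_1,Q_2,\dots$. Their boundaries lie in $N(\tau_j)$. The open sets
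\[
O_i=\Int Q_i\setminus(Q_1\cup\dots\cup Q_{i-1}\cup S_j)
\]
are disjoint and cover $X\setminus(N(\tau_j)\cup S_j)$. For each $i$, consider the maximal cubes contained in $O_i$ among those coming from the chart of $Q_i$. We say that they have colour $j$. The interiors of the cubes of colour $j$ are disjoint, and their union $V_j$ contains $X\setminus(N(\tau_j)\cup S_j)$.

By \eqref{e:empty} the sets $V_j$ cover $X\setminus S_0$. The point $p_i$ lies in $V_j$ for every $j\ne0,i$, and such a $j$ exists. Hence there are closed sets $F_j\subset V_j$ that cover $X$. If $Q$ has colour $j$, then $F_j\cap Q$ is a compact subset of $\Int Q$. If it is non-empty, enclose it in a smaller concentric cube, and let $\mathcal C_j$ consist of these smaller cubes. A compact subset of $F_j$ meets only finitely many cubes of colour $j$. Since the atlas is locally finite with relatively compact domains, $\mathcal C_j$ is locally finite.
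\end{proof}

\noindent
{\bf 2. End of the proof}

\medskip\noindent
By Proposition~\ref{p:merge}, each family $\mathcal C_j$ lies in one polydisc. Thus $\Po(X)\le2n+1$.

For $j\ge1$ choose a small flat closed disc $D_j$ of real dimension $2n-1$ around $p_j$. We take these discs disjoint, and $D_j$ so small that it misses the cubes of $\mathcal C_0$ and $\mathcal C_j$. Take copies $X_0,\dots,X_{2n}$ of $X$. For each $j\ge1$, slit $X_0$ and $X_j$ along $D_j$, discard the rim $\partial D_j$ from both, and glue the sides of the two slits crosswise. The result is a connected complex manifold $Y$ with a locally biholomorphic map $\pi\colon Y\to X$ whose fibres have at most $2n+1$ points.

Lift the cubes of $\mathcal C_j$ to the sheet $X_j$. All these lifts together form a locally finite family of disjoint coordinate cubes in $Y$. By Proposition~\ref{p:merge} they lie in one polydisc, which $\pi$ maps onto $X$. Thus $\Va(X)\le2n+1$. Together with Proposition~\ref{p:lowP} this proves Theorem~1. \qed

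\section{Proof of Theorem 2. Part I}\label{s:slice}

\noindent
In this section we slice $X$ into compact sets along which it has K\"ahler potentials. We write $\cL u$ for the Levi form of a function $u$. Call a compact set $K\subset X$ {\it good} if some neighbourhood of $K$ carries a smooth strictly plurisubharmonic function. Compact subsets of charts are good. The next lemma is an elementary instance of Sibony's theory of $B$-regular sets \cite{Si}.

\begin{lemma}\label{l:sphere}
If $K$ is good and $S=\{|z|=r\}$ is a sphere in a chart, then $K\cup S$ is good.
\end{lemma}

\begin{proof}
Let $u$ be a smooth function on $X$ that is strictly plurisubharmonic near the closure of an open set $N\supset K$. Put $\psi=|z|^2-r^2$. Choose a smooth real function $\beta$ with compact support in the chart, which vanishes near $K$ and equals $1$ on $S\setminus N$. For $\lambda,\mu>0$ set
\[
v=u+\lambda\beta^2(\psi+\mu\psi^2).
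\]
Near $K$ we have $v=u$. At points of $S$,
\begin{align*}
\cL v&=\cL u+\lambda\Bigl(\beta^2\cL\psi+4\beta\re\bigl(\partial\beta\,\overline{\partial\psi}\bigr)+2\mu\beta^2|\partial\psi|^2\Bigr)\\
&\ge\cL u+\lambda\beta^2\cL\psi-\frac{2\lambda}{\mu}|\partial\beta|^2 .
\end{align*}
For large $\lambda$, the form $\cL u+\lambda\beta^2\cL\psi$ is positive definite at all points of $S$. Fix such a $\lambda$ and then take $\mu$ large.
\end{proof}

\begin{proposition}\label{p:slice}
There is a proper smooth function $\rho\colon X\to[0,\infty)$ all of whose level sets are good.
\end{proposition}

\begin{proof}
Choose finitely or countably many charts whose ranges contain the closed ball of radius $2$, and write $B_i(r)$ for the open ball of radius $r$ in the $i$-th chart. We can assume that the balls $B_i(1)$ cover $X$. We shall choose radii $1=r_1<r_2<\dots<2$ and put
\[
W_m=B_1(r_m)\cup\dots\cup B_m(r_m).
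\]
Suppose that $r_m$ has been chosen. By Lemma~\ref{l:sphere}, applied $m$ times, the set
\[
\overline{B_{m+1}(2)}\cup\partial B_1(r_m)\cup\dots\cup\partial B_m(r_m)
\]
is good. If $r_{m+1}$ is close enough to $r_m$, then $\overline W_{m+1}\setminus W_m$ lies in a small neighbourhood of this set, and so is good as well.

Note that $\overline W_m\subset W_{m+1}$. Choose smooth functions $\chi_m\colon X\to[0,1]$ with $\chi_m^{-1}(0)=\overline W_m$ and $\chi_m^{-1}(1)=X\setminus W_{m+1}$. The sum $\rho=\sum_m\chi_m$ is locally finite, and $\rho$ is proper. Every level set of $\rho$ lies in $\overline W_1$ or in one of the sets $\overline W_{m+1}\setminus W_m$.
\end{proof}

\section{Proof of Theorem 2. Part II}\label{s:bricks}

\noindent
Fix a complete Hermitian metric on $X$, with distance $d$ and open balls $B(x,r)$. In view of Proposition~\ref{p:lowS}, Theorem~2 is the case $A=X$, $q=n$ of the following statement.

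\begin{theorem}\label{t:A}
Let $q\ge1$ be an integer and let $A\subset X$ be closed. Assume that each compact subset of $A$ can be covered by $O(\delta^{-2q})$ balls of radius $\delta$ as $\delta\to0$. Then $A$ is contained in a union of $q+1$ Stein open subsets of $X$.
\end{theorem}

\noindent
{\bf Idea of the proof.} We lay $q+1$ courses of bricks along the range of $\rho$, one course for each colour, and stagger the joints so that at each level at most one course is interrupted. Over a brick there is a K\"ahler potential. We use it to build an almost holomorphic function $s$, and the set where $s$ is not too small is Stein. Near a joint, the $q$ uninterrupted courses cover all of $A$ except for tiny neighbourhoods of the common zeros of $q$ such functions. These can be enclosed in disjoint tiny balls, which we give the colour of the interrupted course.

\bigskip\noindent
{\bf 1. Joints and slabs}

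\medskip\noindent
Let $\rho$ be as in Proposition~\ref{p:slice}. Since $\rho$ is proper, we can fix a locally finite cover of $\RR$ by bounded open intervals $J$, and for each $J$ a strictly plurisubharmonic function $u_J$ near $\rho^{-1}(\overline J)$.

Let $w\colon[-1,\infty)\to\bigl(0,\frac1{4q+4}\bigr]$ be a function with Lipschitz constant $\frac1{10(q+1)}$. Define
\[
t_0=-1,\qquad w_m=w(t_m),\qquad t_{m+1}=t_m+w_m,\qquad k_m=w_m^{-8}.
\]
Then $t_m\to\infty$, $t_{q+2}<0$, and
\begin{equation}\label{e:comp}
\tfrac12w_m\le w_l\le2w_m\qquad\text{for }|l-m|\le q+1 .
\end{equation}

\smallskip\noindent
{\it Convention.} In statements about the index $m$ we write $k=k_m$. The letters $c,C$ denote positive constants which may depend on an upper bound for $t_m$, but not otherwise on $m$ or on $w$. We shall make finitely many requirements, each of which holds when $k$ is large in terms of an upper bound for $t_m$. They all hold, for all $m$, provided that $w$ lies below a certain positive non-increasing function $w_*$. Such a $w$ exists, because $w_*$ has a positive minorant with any prescribed Lipschitz constant. We assume from now on that $w$ is chosen in this way.

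\smallskip
The $m$-th {\it slab} is $\Sigma_m=\rho^{-1}[t_m,t_{m+q+1}]$, and its {\it colour} is the class of $m$ modulo $q+1$. Slabs of one colour have disjoint interiors in the range of $\rho$. For large $k$ the interval $[t_m,t_{m+q+1}]$ lies in one of the intervals $J$. We choose one and write $u=u_J$.

Fix a smooth function $\chi\colon\RR\to[0,1]$ with $\chi=1$ on $(-\infty,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$, and put
\[
p_m=k^{1/2}\left(\chi\Bigl(\frac{\rho-t_m}{w_m}\Bigr)+\chi\Bigl(\frac{t_{m+q+1}-\rho}{w_{m+q}}\Bigr)\right).
\]
Then $p_m\ge k^{1/2}$ unless $t_m<\rho<t_{m+q+1}$, and
\begin{equation}\label{e:pen}
|dp_m|\le Ck^{5/8},\qquad |\cL p_m|\le Ck^{3/4}.
\end{equation}
The $m$-th {\it zone} is
\[
Z_m=\rho^{-1}\bigl[t_m-\tfrac12w_{m-1},\,t_m+\tfrac12w_m\bigr].
\]
The zones with $m\ge q+1$ cover $X$. By construction,
\begin{equation}\label{e:active}
Z_m\subset\Sigma_l\quad\text{and}\quad p_l=0\text{ on }Z_m\qquad\text{for }l=m-q,\dots,m-1 .
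\end{equation}

\bigskip\noindent
{\bf 2. The bricks}

\medskip\noindent
Fix $m$. For $a\in\Sigma_m$ let $Q_a$ be the Levi polynomial of $u$ at $a$,
\[
Q_a(z)=u(a)+2\sum_i\frac{\partial u}{\partial z_i}(a)(z_i-a_i)+\sum_{i,j}\frac{\partial^2u}{\partial z_i\partial z_j}(a)(z_i-a_i)(z_j-a_j),
\]
taken in a chart from a finite family fixed for each $J$. By Taylor's formula there is $r\ge c$ such that $u$ and $Q_a$ are defined on $B(a,r)$ and
\begin{equation}\label{e:peak}
c\,d(x,a)^2\le u(x)-\re Q_a(x)\le C\,d(x,a)^2\qquad\text{on }B(a,r).
\end{equation}
Let $\beta_a\colon X\to[0,1]$ be a cut-off function with compact support in $B(a,r)$, equal to $1$ on $B(a,r/2)$, whose first two derivatives are bounded by $C$.

Choose a maximal $k^{-1/2}$-separated subset $\Lambda_m\subset\Sigma_m$. It has at most $Ck^n$ points. Given coefficients $\gamma_a\in\Delta$, put
\[
s_m=\sum_{a\in\Lambda_m}\gamma_a\,\beta_a\,e^{kQ_a},\qquad \sigma_m=|s_m|\,e^{-ku}.
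\]
Both functions extend by zero to $X$. By \eqref{e:peak}, we have $\sigma_m\le Ck^n$, and $\sigma_m$ is $Ck^{n+1}$-Lipschitz. Finally set
\[
\eps_m=e^{-k^{1/4}},\qquad \theta_m=\min\bigl\{\eps_me^{p_m},\,k^{n+1}\bigr\},\qquad f_m=\sigma_m-\theta_m,
\]
and define the $m$-th {\it brick} by
\[
U_m=\{f_m>0\}.
\]
Where $p_m\ge k^{1/2}$ we have $\theta_m=k^{n+1}$, and so $f_m\le-1$. Hence $\overline U_m$ is a compact subset of $\rho^{-1}(t_m,t_{m+q+1})$. In particular, bricks of one colour are disjoint. By \eqref{e:pen}, the function $f_m$ is $Ck^{n+13/8}$-Lipschitz.

\begin{lemma}\label{l:stein}
For every choice of the coefficients, $U_m$ is Stein.
\end{lemma}

\begin{proof}
On $\overline U_m$ we have $k^{n+1}>\sigma_m\ge\theta_m$, and hence $\sigma_m\ge\eps_me^{p_m}\ge\eps_m$. The function
\[
\varphi=\log\eps_m+p_m+ku-\log|s_m|
\]
is therefore smooth near $\overline U_m$. It is negative on $U_m$ and zero on $\partial U_m$. It suffices to show that $\varphi$ is strictly plurisubharmonic on $U_m$, since then $-\log(-\varphi)$ is a strictly plurisubharmonic exhaustion function.

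Fix $x\in U_m$ and write $s_m=h+g$, where $h$ is the sum of the terms with $d(a,x)<r/4$. Then $h$ is holomorphic near $x$. By \eqref{e:peak}, the derivatives of order $\le2$ at $x$ are bounded by $Ck^{n+2}e^{ku(x)}$ for $h$, and by $Ck^{n+2}e^{ku(x)-ck}$ for $g$. For large $k$ it follows that $|h(x)|\ge\frac12\eps_me^{ku(x)}$. So the derivatives of order $\le2$ of $g/h$ at $x$ are bounded by
\[
Ck^{3n+6}\,\eps_m^{-3}\,e^{-ck},
\]
which tends to $0$ as $k\to\infty$. Near $x$ we have $\log|s_m|=\log|h|+\re\log(1+g/h)$, and the first term is pluriharmonic. Hence the Levi form of $\log|s_m|$ at $x$ has norm at most $1$. Together with \eqref{e:pen} this gives, for every unit vector $v$ at $x$,
\[
\cL\varphi(v)\ge ck-Ck^{3/4}-1>0 . \qedhere
\]
\end{proof}

\noindent
{\bf 3. The choice of the coefficients}

\medskip\noindent
Let all coefficients of all the functions $s_m$ be independent and uniformly distributed in $\Delta$.

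\begin{lemma}\label{l:prob}
For $y\in X$ and $0<\eta<1$, the probability that $|f_m(y)|\le\eta$ is at most $Ck^n\eta$. For $y\in\Sigma_m$, the probability that $\sigma_m(y)\le\eta$ is at most $C\eta^2$.
\end{lemma}

\begin{proof}
If $y\notin\Sigma_m$, then $f_m(y)\le-1$. If $y\in\Sigma_m$, then some $a\in\Lambda_m$ satisfies $d(y,a)\le k^{-1/2}$. By \eqref{e:peak}, the factor multiplying $\gamma_a$ in $\zeta=s_m(y)e^{-ku(y)}$ has modulus at least $c$. Conditioning on the other coefficients, we see that the random variable $\zeta\in\CC$ has density at most $C$. Moreover $|\zeta|\le Ck^n$. The two events confine $\zeta$ to an annulus of width at most $2\eta$ and to a disc of radius $\eta$, respectively.
\end{proof}

Now fix $m\ge q+1$ and put $\delta=\delta_m=e^{-k^{1/4}/4}$. By \eqref{e:comp} we have $\eps_l\le\delta$ for $m-q-1\le l\le m$. For these $l$ and large $k$, the Lipschitz constants of $\sigma_l$ and $f_l$ are at most $k^{n+2}-1$.

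Choose a maximal $\delta$-separated subset $Y_m$ of $A\cap Z_m$. By assumption it has at most $C\delta^{-2q}$ points. Call $y\in Y_m$ {\it suspect} if
\[
\sigma_l(y)\le k^{n+2}\delta\qquad\text{for all }l=m-q,\dots,m-1 .
\]

\begin{proposition}\label{p:choice}
The coefficients can be chosen so that, for every $m\ge q+1$,
\begin{itemize}
\item[(i)] at most $\delta^{-1/4}$ points of $Y_m$ are suspect;
\item[(ii)] every suspect $y\in Y_m$ satisfies $|f_l(y)|>\delta^{1/4}$ for $l=m-q-1$ and for $l=m$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $b=q(2n+4)$. By \eqref{e:active}, Lemma~\ref{l:prob} and independence, a given point of $Y_m$ is suspect with probability at most $Ck^b\delta^{2q}$. The expected number of suspect points is therefore at most $Ck^b$. By Markov's inequality, (i) fails with probability at most $Ck^b\delta^{1/4}$.

The functions $f_{m-q-1}$ and $f_m$ are independent of those that decide whether a point is suspect. By Lemma~\ref{l:prob}, (ii) fails with probability at most $Ck^{b+n}\delta^{1/4}$.

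Since $\delta$ decays faster than every power of $k$, the sum of these two probabilities is at most $\frac1{10}w_me^{-t_m}$ for large $k$. Finally,
\[
\frac1{10}\sum_mw_me^{-t_m}\le\frac e{10}\int_{-1}^\infty e^{-t}\,dt=\frac{e^2}{10}<1 .
\]
So with positive probability (i) and (ii) hold for all $m$.
\end{proof}

\noindent
{\bf 4. End of the proof}

\medskip\noindent
Fix coefficients as in Proposition~\ref{p:choice}, and let $R=A\setminus\bigcup_lU_l$ be the part of $A$ missed by the bricks. Let $Y_m'$ be the set of $y\in Y_m$ that lie within distance $\delta$ of a point of $R\cap Z_m$. The balls $B(y,2\delta)$ with $y\in Y_m'$ cover $R\cap Z_m$.

\begin{lemma}\label{l:room}
The set $Y_m'$ has at most $\delta^{-1/4}$ points. For $y\in Y_m'$, the ball $B(y,\delta^{1/3})$ lies in $\rho^{-1}(t_{m-1},t_{m+1})$ and meets no brick of the colour of $m$.
\end{lemma}

\begin{proof}
Let $x\in R\cap Z_m$ with $d(x,y)\le\delta$. For $l=m-q,\dots,m-1$ we have $x\notin U_l$ and $p_l(x)=0$, and so $\sigma_l(x)\le\eps_l\le\delta$. Hence $y$ is suspect, and the first claim follows from~(i).

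The inclusion holds because $|d\rho|\le C$ near $Z_m$ and $\delta^{1/3}$ is much smaller than $w_m$. The only bricks of the colour of $m$ that can meet $\rho^{-1}(t_{m-1},t_{m+1})$ are the $U_l$ with $l=m-q-1$ or $l=m$. For these $l$ we have $f_l(x)\le0$, and so $f_l(y)\le k^{n+2}\delta<\delta^{1/4}$. By (ii) this forces $f_l(y)<-\delta^{1/4}$. Since $k^{n+2}\delta^{1/3}<\delta^{1/4}$, the function $f_l$ is negative on $B(y,\delta^{1/3})$.
\end{proof}

Two intersecting balls of radii $r_1,r_2$ lie in one ball of radius at most $r_1+r_2$, centred on a shortest geodesic between their centres. Starting from the balls $B(y,2\delta)$ with $y\in Y_m'$, apply this repeatedly. We arrive at a finite family $\mathcal B_m$ of disjoint balls that cover $R\cap Z_m$ and whose radii add up to at most $2\delta^{3/4}$. Each of them contains a point $y\in Y_m'$, and hence lies in $B(y,\delta^{1/3})$. These balls are Stein for large $k$, because the squared distance from a point is strictly plurisubharmonic near that point, locally uniformly in the point.

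For $j=0,\dots,q$ let $\Omega_j$ be the union of the bricks $U_m$ and of the balls in $\mathcal B_m$, over all $m\equiv j$ modulo $q+1$. Since $q+1\ge2$, the intervals $(t_{m-1},t_{m+1})$ with $m\equiv j$ are disjoint. By Lemmas~\ref{l:stein} and~\ref{l:room}, $\Omega_j$ is thus a disjoint union of Stein open sets, and so it is Stein. The sets $\Omega_0,\dots,\Omega_q$ cover $A$. This proves Theorem~\ref{t:A}, and with it Theorem~2. \qed

\section{A few consequences and questions}\label{s:further}

\noindent
{\bf 1. \v Cech complexes.} By Theorem~2, every complex $n$-manifold has one cover by $n+1$ open sets whose alternating \v Cech complex computes the cohomology of all coherent sheaves. This complex ends in degree $n$. The classical vanishing of coherent cohomology above the dimension therefore holds on the level of cochains, just as it does for projective varieties.

\bigskip\noindent
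{\bf 2. Neighbourhoods of subvarieties.} Barlet \cite{Ba}, in the compact case, and Demailly \cite{De} showed that an analytic subset of dimension $q$ has arbitrarily small $(q+1)$-complete neighbourhoods. For subsets of manifolds we obtain the following covering statement.

\begin{corollary}\label{c:sub}
Let $A\subset X$ be a closed analytic subset of complex dimension at most $q$, or a closed smooth submanifold of real dimension at most $2q$. Then $A$ has a basis of neighbourhoods each of which is a union of $q+1$ Stein open sets.
\end{corollary}

\begin{proof}
For $q=0$ the set $A$ is discrete and the claim is clear. Otherwise apply Theorem~\ref{t:A} with an arbitrary open neighbourhood of $A$ in place of $X$. The covering hypothesis is evident for submanifolds. For analytic sets it follows from the local finiteness of the volume and Lelong's lower bound for the volume in small balls.
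\end{proof}

By Proposition~\ref{p:lowS}, the number $q+1$ cannot be lowered for any compact complex submanifold of dimension $q$.

\bigskip\noindent
{\bf 3. Open manifolds and balls.} For non-compact $X$, Theorem~2 gives only an upper bound. If $X$ is connected and non-compact, then coherent cohomology vanishes in degree $n$ as well, see \cite{Siu,De}.

\begin{question}
Is every connected non-compact complex manifold of dimension $n$ a union of $n$ Stein open subsets?
\end{question}

Forn\ae ss and Stout \cite{FS3} also proved a version of their theorem for the unit ball of $\CC^n$. Our proof of Theorem~1 uses that cubes tile space, and it does not apply to balls.

\begin{question}
Does Theorem~1 remain true with the unit ball in place of $\Delta^n$?
\end{question}

\end{document}
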